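\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{propo}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\zs}{\mathbb Z}
\newcommand{\rs}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathbf i}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title{Dense facets for the Gale-Robinson pinecones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The terms of a three-term Gale-Robinson sequence count the perfect matchings of graphs called pinecones. Bousquet-M\'elou, Propp and West, who introduced these graphs, observed that they make sense for real parameters. They expected a limit law for random matchings, also at irrational parameters, and asked for the boundary between the ordered and disordered regions. We prove that a limit shape exists for all non-degenerate real parameters. For integer parameters, we show that every gaseous phase allowed by the Newton polygon occurs. Our main result is that for a generic real parameter, in the sense of Baire, the limit shape has infinitely many facets: their union is dense in the pinecone, and their slopes are dense in the set of all possible slopes.
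\end{abstract}
\maketitle

\section{Introduction}

A perfect matching of a planar bipartite graph can be viewed as a surface, and on a large piece of a periodic graph a random matching is close to a deterministic \emph{limit shape}. This shape has a curved part, the \emph{liquid region}, and flat parts, or \emph{facets}. A facet is \emph{frozen} if its slope is extreme. It is \emph{gaseous} if its slope is an interior conical point of the surface tension. A periodic graph has only finitely many gaseous slopes~\cite{KOS}, and arctic curves separate its facets from the liquid region.

The pinecones of Bousquet-M\'elou, Propp and West~\cite{BPW} lead out of the periodic world. Their matching numbers satisfy the Gale-Robinson recurrence
$$
a(n)a(n-m)=a(n-i)a(n-j)+a(n-k)a(n-\ell),
$$
where $m=i+j=k+\ell$ and $j$ is the smallest parameter. The graphs depend only on the ratios $\iota=i/j$, $\kappa=k/j$, $\lambda=\ell/j$ and $t=(n+1)/j$, which can be given real values. Section~5.2 of~\cite{BPW} predicts a limit law as $t\to\infty$, whether the ratios are rational or not, and asks for the analogue of the arctic circle.

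We show that the limit shape exists, but that in general it has no open liquid region at all. Throughout, we assume $\kappa,\lambda>1$. For integers, this only excludes the degenerate case $\{i,j\}=\{k,\ell\}$, where the two terms on the right of the recurrence coincide.

\subsection{Contents}
In Section~\ref{sec:pinecones} we place the pinecones inside quasi-periodic subgraphs of the square grid. In Section~\ref{sec:law} we prove that they have a limit shape, which depends continuously on the parameters (Theorem~\ref{thm:law}).

Section~\ref{sec:open} deals with integer parameters. We prove that every interior lattice point of the Newton polygon is a gaseous slope (Theorem~\ref{thm:open}). When $\gcd(i,j,k,\ell)=1$, the number of these slopes is
\begin{equation}\label{genus}
g=1+\frac{m-\gcd(i,k)-\gcd(i,\ell)-\gcd(j,k)-\gcd(j,\ell)}2 .
\end{equation}
In Section~\ref{sec:persist} we show that a definite part of each gaseous phase survives on open sets of real parameters. In Section~\ref{sec:facets} we turn gaseous phases into facets. For integer parameters there are exactly $g$ gaseous facets (Theorem~\ref{thm:rational}). The main result is Theorem~\ref{thm:main}: \emph{for a dense $G_\delta$ set of parameters, every disc on which the limit shape is not affine meets a gaseous facet, and the slopes of these facets are dense.}

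\subsection{Strategy, and connections with previous work}
Limit shapes with gaseous facets have been computed by Berggren and Borodin~\cite{BB}, Boutillier and de Tili\`ere~\cite{BdT}, Bobenko and Bobenko~\cite{BoBo} and, for general Newton polygons, by Berggren, Borodin and George~\cite{BBG}. Di Francesco and Vu~\cite{DFV} found arctic curves for pinecones with special weights. Some of these papers allow quasi-periodic weights, but always with a spectral curve of finite genus, and hence with finitely many gaseous slopes.

Our overall plan is the one that gave Cantor spectrum for the almost Mathieu operator at generic frequencies~\cite{BS,CEY}: open the gaps at rational frequencies, perturb, and apply Baire's theorem. Here there is no small coupling constant, and the graph depends discontinuously on its phase. This discontinuity is what opens the gaps: moving one edge per period produces a translate of the graph, and we show that this is incompatible with a node of the spectral curve. It also means that a small change of parameters creates lines of defects, which can split a gap. We bound the number of pieces using the quantization of gaseous slopes. We then keep one piece open by a finite-size criterion in the spirit of Simon~\cite{Si}.

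Several tools are borrowed. The variational principle follows Cohn, Kenyon and Propp~\cite{CKP}; see~\cite{KMT} for a version in a random environment. Lemma~\ref{lem:average} is a form of Sheffield's cluster swapping~\cite{Sh}, and Lemma~\ref{lem:zeros} is an oscillation argument of Gantmacher-Krein type~\cite{GK}. The formula for periodic limit shapes in Section~\ref{sec:formula} is an instance of the method of~\cite{KO2,KP,BB,BoBo,BBG}. We include its proof because we need its stability as the genus grows.

\section{Pinecones with real parameters}\label{sec:pinecones}

\subsection{The lattices}
Colour the vertex $(x_1,x_2)$ of the square grid black if $x_1+x_2$ is even, and white otherwise. A vertical edge is \emph{even} if its lower endpoint is black, and \emph{odd} otherwise. For a \emph{site} $(u,r)\in\zs^2$, let $e(u,r)$ be the odd edge with lower endpoint $(2u+r+1,r)$. A shift of sites by $(u,r)$ is thus a translation by $(2u+r,r)$. We use the parameter
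$$
\om=(\alpha,\beta)=(1/\iota,\kappa/\iota)\in\T:=\{0<\alpha<\beta<1\},
$$
and recall that $\lambda=\iota+1-\kappa$. Given $\theta\in\rs$, the \emph{phase} of $(u,r)$ is $\theta+\alpha u+\beta r$. The lattice $G(\om,\theta)$ consists of all horizontal edges, all even edges, and those $e(u,r)$ for which the phases of $(u-1,r)$ and $(u,r)$ have different integer parts.

In~\cite{BPW}, the odd edges in row $r\ge0$ of the pinecone $P(t;\om)$ lie at those abscissas
$$
2c+r-3-2\lfloor(\iota+1)c+\kappa r+\iota-t\rfloor,\qquad c\ge0,
$$
that exceed $r$. For row $-r$ one replaces $\kappa$ by $\lambda$, which amounts to replacing $(r,c)$ by $(-r,c+r)$. As $c$ runs over $\zs$, the abscissa $2u+r+1$ occurs exactly when $\alpha(2-t)+\alpha u+\beta r$ lies in $[0,\alpha)$ modulo $1$. Hence $P(t;\om)$ is an induced subgraph of $G(\om,\alpha(2-t))$. Up to a bounded error it fills $t\Omega$, where $\Omega=\Omega_\om$ is the open convex quadrilateral with vertices
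$$
(0,0),\qquad (1,1)/\kappa,\qquad(2,0),\qquad(1,-1)/\lambda .
$$

When the phase of $(u,r)$ increases through an integer, $e(u+1,r)$ is replaced by $e(u,r)$. We call this a \emph{flip}. These two edges and the even edge between them span a \emph{ladder}, with four corners and two middle vertices. Since $0<\alpha<\beta<1$, the middle vertices carry no odd edge, and ladders whose phases agree modulo $1$ are disjoint.

\begin{Lemma}\label{lem:flip}
In a finite graph containing the ladder, a flip multiplies the matching number by a factor in $[1/2,2]$. This remains true if some vertices other than the middle ones are deleted.
\end{Lemma}
\begin{proof}
Fix the set of corners matched inside the ladder. The numbers of completions before and after the flip are $(2,1)$ for the left pair and $(1,2)$ for the right pair, or the reverse. They are $(1,1)$ for the empty set, the full set and the two diagonal pairs. No other set can be completed.
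\end{proof}

\subsection{Height functions}
A \emph{pattern} on a convex polygon $D$ is a set of disjoint edges, each meeting $D$, that covers the vertices of $D$. Its \emph{height function} lives on the cells of the grid. When we cross an edge of the grid with its black endpoint on our left, the height increases by $3/4$ if the edge is used, and decreases by $1/4$ otherwise. We normalize so that any two height functions differ by integers; their maximum and minimum are then height functions. The level lines of their difference are the alternating paths and cycles of the two patterns. We write $Z(D,h)$ for the number of patterns that agree with $h$ on the edges leaving $D$. We say that $h$ is \emph{$\Delta$-flat of slope $s$} if it is within $\Delta$ of an affine function of gradient $s$.

Let $N=N_\om$ be the quadrilateral defined by $s\cdot\tau\le1/2$ for
\begin{equation}\label{tau}
\tau=(-1,1),\quad(-1,-1),\quad(2\kappa-1,-1),\quad(2\lambda-1,1).
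\end{equation}
Let $d(x,y)$ be the maximum of $h(y)-h(x)$ over the perfect matchings of $G(\om,\theta)$. The constants in this subsection are uniform in $\theta$ and locally uniform in $\om$.

\begin{Lemma}\label{lem:polygon}
We have $d(x,y)=\max_{s\in N}s\cdot(y-x)+O(1)$. Every Lipschitz function with gradient in $N$ is within $O(1)$ of a height function.
\end{Lemma}
\begin{proof}
Start in a cell whose lower left corner is black, and step up or down. Then either step one cell west, or go east until the next edge to cross is an odd edge of the lattice. Each of these four moves raises the height by at most $1/2$, with equality if no used edge is crossed. The odd edges of adjacent rows interleave, so that repeating a move gives a path within bounded distance of a line, with mean step one of the vectors~\eqref{tau}. Two such paths give the upper bound on $d$.

Now consider the two \emph{brickwork} matchings, made of the horizontal edges whose left endpoint has a given colour; the matching made of all even edges; and the matching made of all odd edges, completed horizontally (which is possible by interleaving). Each gives equality for two of the moves. So these matchings are $O(1)$-flat, their slopes are the four vertices of $N$, and the lower bound follows. Finally, a function $f$ with gradient in $N$ is approximated by $\min_x(\tilde f(x)+d(x,\cdot))$, where $\tilde f$ is $f$ rounded to permitted values.
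\end{proof}

The same paths show that scaling limits of patterns have gradient in $N$. The horizontal matching of a pinecone has height $-|x_2|/2+O(1)$. Accordingly, a function on $\overline\Omega$ is \emph{admissible} if it has gradient in $N$ and equals $-|x_2|/2$ on $\partial\Omega$. The sides of $\Omega$ are parallel to the vectors~\eqref{tau}, and these boundary values increase by exactly $1/2$ along each $\tau$.

\begin{Lemma}[{\bf Gluing}]\label{lem:glue}
Let $h$ be a pattern on $D$ and $\chi$ a perfect matching of the lattice, both $\Delta$-flat on $D$, of slope $s$ in the interior of $N$. If $D'\subset D$ is at distance at least $C(\Delta+1)$ from $\partial D$, then $Z(D,\chi)\ge Z(D',h)$. The constant $C$ is locally uniform in $s$.
\end{Lemma}
\begin{proof}
Shift $h$ by an integer so that it is close to $\chi$. Let $\chi^+=\min_x(\chi(x)+d(x,\cdot))$ and $\chi^-=\max_x(\chi(x)-d(\cdot,x))$, where $x$ runs over the boundary cells of $D$. The median of $\chi^-,h,\chi^+$ equals $\chi$ on these cells. By Lemma~\ref{lem:polygon}, it equals $h$ on $D'$.
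\end{proof}

\begin{Lemma}[{\bf Averaging}]\label{lem:average}
Let $h_1,\dots,h_p$ be patterns on $D\supset D'$. There is a pattern $h$ on $D$, everywhere within $1$ of their mean, such that $\log Z(D',h)\ge\frac1p\sum_\nu\log Z(D',h_\nu)$.
\end{Lemma}
\begin{proof}
Given $h$ and $h'$, exchange the two patterns along some level lines so that the difference only takes the values $0$ and $1$. This gives the height functions $h^+=h'+\lceil(h-h')/2\rceil$ and $h^-=h'+\lfloor(h-h')/2\rfloor$. Making these exchanges only along the paths that reach $\partial D'$ is an injection, which shows that
$$
Z(D',h)Z(D',h')\le Z(D',h^+)Z(D',h^-).
$$
As long as two functions of the list differ by at least $2$ somewhere, replace them in this way. The sum of the functions is unchanged and the sum of their squares decreases, so the process stops. Take the best function of the final list.
\end{proof}

\section{The limit law}\label{sec:law}

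\subsection{The surface tension}
Write $(x_1,x_2)^\perp=(-x_2,x_1)$, and let $\vec e$ be the vector from the black to the white end of $e$. A \emph{field} $B\in\rs^2$ gives $e$ the weight $\exp(B\cdot\vec e^{\,\perp})$. The weight of a pattern on $D$ is then $\exp(B\cdot\int_D\nabla h+O(|\partial D|))$. It depends only on the edges leaving $D$, so Lemma~\ref{lem:flip} still holds in a field. Let $Z_B(D)$ be the total weight of all patterns. For $\rho$ even, put $Q_\rho=[0,\rho)^2$ and
$$
f_\rho(\om,B)=\rho^{-2}\int_0^1\log Z_B(Q_\rho)\,d\theta .
$$
The average of a local function of the lattice over the sites of a large square tends to its integral in $\theta$, uniformly in $\theta$. This follows from periodicity if $\om$ is rational, and from Weyl's theorem otherwise. The integral is continuous in $\om$. Cutting a large square $Q$ into translates of $Q_\rho$, and averaging over the position of the cuts, we obtain
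$$
\log Z_B(Q)\le|Q|\left(f_\rho+C/\rho+o(1)\right)
$$
uniformly in $\theta$. Hence $f_\rho$ tends to a convex function $R(B)=R_\om(B)$, and $R\le f_\rho+C/\rho$.

The \emph{surface tension} $\sigma=\sigma_\om$ is the Legendre transform of $R$. By Lemma~\ref{lem:polygon} it is bounded on $N$ and infinite outside. Being convex and lower semicontinuous on a polygon, it is continuous on $N$. An interior slope $s$ is \emph{gaseous} if $\partial\sigma(s)$ has non-empty interior. This interior, on which $R$ is affine, is called a \emph{hole}.

\begin{propo}\label{prop:entropy}
Let $\eps>0$.
\begin{itemize}
\item[(a)] Let $v$ have gradient in $N$ on a convex polygon $D$. For $\delta$ small and $t$ large, at most $\exp t^2(\eps-\int_D\sigma(\nabla v))$ patterns on $tD$ are within $\delta t$ of $tv(\cdot/t)$.
\item[(b)] Let $s$ be an interior slope. For $\delta$ small and $t$ large, every perfect matching $\chi$ that is $\delta t$-flat of slope $s$ on $Q_t$ satisfies $\log Z(Q_t,\chi)\ge-t^2(\sigma(s)+\eps)$.
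\end{itemize}
Both bounds are uniform in $\theta$. Moreover, $R_\om(B)$ is continuous in $(\om,B)$.
\end{propo}
\begin{proof}
(a) Cut $D$ into small squares, up to a small area. If $v$ has mean gradient $s$ on one of them, $Q$, then at most $Z_B(tQ)\exp t^2(C\delta-|Q|B\cdot s)$ patterns on $tQ$ are close to $v$. Optimize $B$ in each square, and let the mesh tend to $0$.

(b) Let $R$ be differentiable at $B$, with gradient $s'$. The only maximizers of $\int(B\cdot\nabla v-\sigma(\nabla v))$ are affine of slope $s'$. By (a) and compactness, the patterns on $Q_\rho$ that are not $\delta\rho$-flat of slope $s'$ weigh at most $e^{\rho^2(R(B)-c)}$ in total, with $c>0$. On the other hand, $\rho^{-2}\log Z_B(Q_\rho)$ is at most $R(B)+o(1)$, and its mean tends to $R(B)$. So for all $\theta$ outside a set of measure $o(1)$, there are at least $\exp(-\rho^2(\sigma(s')+C\delta))$ flat patterns. Let $Q'$ be the concentric square of side $(1-\eps)\rho$. Some $\delta\rho$-flat pattern $h$ then satisfies
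\begin{equation}\label{block}
\log Z(Q',h)\ge-\rho^2(\sigma(s')+C\eps),
\end{equation}
provided $\delta$ is small.

Every subdifferential of $R$ is the convex hull of limits of gradients. Thus $(s,\sigma(s))$ is a limit of rational convex combinations of points $(s',\sigma(s'))$, and Lemma~\ref{lem:average} gives~\eqref{block} with $s$ in place of $s'$ and $2\delta$ in place of $\delta$. Now fix a large $\rho$. By Lemma~\ref{lem:glue}, we may shrink $Q_t$ slightly and assume that $\chi$ is $O(1)$-flat. Cut the square into translates of $Q_\rho$, apply Lemma~\ref{lem:glue} in each, and average over the position of the cuts. This proves (b).

The inequality $R\le f_\rho+C/\rho$ shows that $R$ is upper semicontinuous in $\om$. The lower bound just obtained for $-\sigma(s)$ only involves the integral in $\theta$ of a function of the lattice near $Q_\rho$. It therefore persists for nearby $\om$, so $R$ is also lower semicontinuous. Finally, $R$ is locally uniformly Lipschitz in $B$.
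\end{proof}

\subsection{Rational parameters}\label{sec:KOS}
Let $\om$ be rational, with least common denominator $q$. The lattice is invariant under the group $\Lambda$ of shifts with $\alpha u+\beta r\in\zs$, which has index $q$, and it does not depend on $\theta$ up to translation. The \emph{lattice slopes} are the points of $(0,1/2)+\Lambda^*$, where $\Lambda^*$ is the dual of $\Lambda$ viewed as a group of translations.

The Kasteleyn operator $K_B$ maps functions on black vertices to functions on white vertices. Its entries are the edge weights, with a minus sign when the black end is east of the white end. The \emph{spectral curve} is the set of complex multipliers along $\Lambda$ for which $K_0$ has a null vector. It is the zero set of a finite determinant. Its \emph{amoeba} is the set of $B$ for which $K_B$ has a non-zero bounded null vector. For other $B$, the operator $K_B$ is invertible on $\ell^2$.

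By Proposition~\ref{prop:entropy}, $\sigma$ is the surface tension of Kenyon, Okounkov and Sheffield, taken per unit area. We use the following results from~\cite{KOS}; see also~\cite{KO1,MR,Sh}.
\begin{itemize}
\item[(K1)] $R(B)$ is the trace per unit area of $\frac12\log K_B^*K_B$. For each interior slope $s$ there is an ergodic Gibbs measure $\mu_s$ of slope $s$ and entropy $-\sigma(s)$. It is extremal, and it is the limit of the measures on large tori with field $B\in\partial\sigma(s)$.
\item[(K2)] $\det D^2R=\pi^{-2}$ in the interior of the amoeba, and $R$ is affine on each component of its complement. The bounded components are the holes, and their slopes are lattice slopes. For an interior lattice slope $s$, the set $\partial\sigma(s)$ is either bounded by the image of a real oval of the curve, or is the image of an isolated real node. The same holds for arbitrary positive periodic edge weights.
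\item[(K3)] The real locus cuts the compact normalized curve into two halves. One of them, $\Sigma$, maps diffeomorphically onto the interior of the amoeba, and
$$
\zeta=\pi s+\ii B^\perp,\qquad s=\nabla R(B),
$$
is holomorphic on $\Sigma$. The boundary of $\Sigma$ consists of the ovals and an outer circle, which carries the punctures. On that circle $s$ is piecewise constant and goes once monotonically around $\partial N$, jumping along a side at each puncture.
\end{itemize}

\subsection{The limit shape}
\begin{Lemma}\label{lem:strict}
For every $\om\in\T$, no supporting plane touches the graph of $\sigma$ along a segment.
\end{Lemma}
\begin{proof}
For rational $\om$, (K2) gives $\det D^2\sigma\ge\pi^2$ in the interior of $N$, in the sense of Alexandrov. This inequality passes to limits, so it holds for all $\om$. Suppose that, after an affine normalization, $\sigma\ge0$ vanishes on a segment of $\{s_2=0\}$ and is finite just above it. The functions $\sigma(s_1,\eps s_2)/\eps$ satisfy the same inequality. As $\eps\to0$ they decrease to a convex function that is linear in $s_2$. Its Monge-Amp\`ere measure vanishes, a contradiction.
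\end{proof}

\begin{Theorem}[{\bf The limit law}]\label{thm:law}
For every $\om\in\T$, the functional $\int_\Omega\sigma(\nabla v)$ has a unique admissible minimizer $H=H_\om$. The rescaled height function of a uniform perfect matching of $P(t;\om)$ converges uniformly to $H$, in probability. Both $H$ and the minimum depend continuously on $\om$.
\end{Theorem}
\begin{proof}
The graph of the boundary values is a skew quadrilateral. Orient its edges $e_1,\dots,e_4$ upwards. They are positive multiples of the vectors $(\tau,1/2)$, and $e_1+e_3=e_2+e_4$. Let $v_0$ be the function whose graph is the doubly ruled surface spanning this quadrilateral. An interior tangent plane contains vectors $(1-a)e_1-ae_3$ and $(1-b)e_2-be_4$, with $0<a,b<1$. Hence the four edges point strictly to the same side of it. This is the upper side, since the vectors $\tau$ positively span the plane. So $\nabla v_0$ lies in the interior of $N$.

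A minimizer exists by compactness. Suppose that there are two, and let $v$ be their mean, also a minimizer. On a set of positive measure, $\nabla v$ is the midpoint of a segment on which $\sigma$ is affine. There $\partial\sigma(\nabla v)$ is empty by Lemma~\ref{lem:strict}, so the derivative of $\sigma$ towards any interior point is $-\infty$. Then $(1-\eps)v+\eps v_0$ does better than $v$ for small $\eps$. This proves uniqueness.

Next let $v=(1-\eps)H+\eps v_0$. By Lemma~\ref{lem:polygon}, some height function is within $O(1)$ of $tv(\cdot/t)$. Taking a median, as in Lemma~\ref{lem:glue}, we give it the exact boundary values of the pinecone while changing it by $O(1)$. Cover almost all of $\Omega$ by disjoint small squares centred at points where $v$ is differentiable, and apply Proposition~\ref{prop:entropy}(b). Letting $\eps\to0$, we find at least $\exp(-t^2(\int\sigma(\nabla H)+o(1)))$ matchings. By part (a) and compactness, those that stay away from $H$ are exponentially fewer.

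Finally, let $\om'\to\om$. The functional is lower semicontinuous in $(\om,v)$, since it is the supremum of $\int(B\cdot\nabla v-R_\om(B))$ over piecewise constant fields. The affine map of $\rs^3$ that carries the skew quadrilateral of $\om$ to that of $\om'$ carries admissible graphs to admissible graphs. Applied to $(1-\eps)H+\eps v_0$, it shows that the minimum is upper semicontinuous. Uniqueness now gives $H_{\om'}\to H_\om$.
\end{proof}

The \emph{facet} of slope $s$ is the largest open set on which $\nabla H=s$, when it is not empty. It is \emph{gaseous} if $s$ is.

\section{All gaseous phases occur}\label{sec:open}

In this section $\om$ is rational.

\begin{Lemma}\label{lem:zeros}
A non-zero real null vector $\psi$ of $K_0$, with real multipliers along $\Lambda$, cannot vanish at all neighbours of a white vertex. The same holds for the transpose of $K_0$, with the colours exchanged.
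\end{Lemma}
\begin{proof}
The equation at the white vertex $(x,y)$ reads
$$
\psi(x+1,y)=\psi(x-1,y)+\psi(x,y-1)+\epsilon\,\psi(x,y+1),\qquad\epsilon\in\{0,1\}.
$$
The values on two consecutive columns form a vector $(v_y)$, with $v_{y+n}=zv_y$ for some even vertical period $n$ and some real $z\ne0$. Moving east, we apply operations $v_y\leftarrow v_y+v_{y\pm1}$. Their product over a horizontal period is an invertible $n\times n$ matrix $A$, and $v$ is an eigenvector of $A$. It suffices to show that no two consecutive entries of $v$ vanish.

Call $p$ \emph{good} if $(-1)^{p-1}z>0$. For good $p$, the $p$th exterior power of each operation has non-negative entries and positive diagonal. Every operation $v_y\leftarrow v_y+v_{y-1}$ occurs, so $\bigwedge^pA$ is primitive. By the Perron-Frobenius theorem, the $p$ largest eigenvalues of $A$ are strictly larger in modulus than the others. Moreover, the corresponding invariant subspaces $E_p$ of $A$ and $E'_p$ of $A^T$ have positive Pl\"ucker coordinates $\Delta_I$.

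If $1$ is good and $v$ spans $E_1$ or $(E'_{n-1})^\perp$, then $v$ has no zero. Otherwise $v$ lies in the plane $E_p\cap(E'_{p-2})^\perp$, for some good $p$. The Pl\"ucker coordinate of this plane at two consecutive indices is
$$
\sum_{I\not\ni y-1,\,y}\Delta_{I\cup\{y-1,y\}}(E_p)\,\Delta_I(E'_{p-2})>0 ,
$$
so $v_{y-1}$ and $v_y$ do not both vanish. The transposed equation has the same form after a half-turn.
\end{proof}

\begin{Theorem}[{\bf All holes are open}]\label{thm:open}
For rational $\om\in\T$, every interior lattice slope is gaseous. The number of these slopes is given by~\eqref{genus}.
\end{Theorem}
\begin{proof}
Otherwise, by (K2), the spectral curve has an isolated real node. Let $\hat K$ be the finite Kasteleyn matrix at this point. The determinant, as a function of the real multipliers, has a strict local extremum there, with value $0$.

We claim that the derivative of $\det\hat K$ with respect to each edge weight vanishes. If not, a small change of this weight would leave no real point of the curve near the node. But by (K2), and the continuity of the surface tension in the weights, an oval or a node must remain nearby.

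If $\hat K$ had corank $1$, with null vectors $\psi$ and $\psi^*$ on the two sides, the claim would give $\psi(b)\psi^*(w)=0$ for every edge $bw$. This contradicts Lemma~\ref{lem:zeros}. A null vector that vanishes at two neighbours of a vertex of degree $3$ vanishes at the third, so the lemma also excludes corank $3$ or more. Thus the corank is $2$.

Now increase $\theta$ by $1/q$. This flips exactly one ladder per period. Let $b_1w_1$ and $b_2w_2$ be its two odd edges, and add $\xi_1$ and $\xi_2$ to their weights. The determinant is affine in each $\xi_\nu$, and $\hat K$ has corank $2$. So the determinant becomes
$$
c\,\xi_1\xi_2\,\det(\psi_\mu(b_\nu))\,\det(\psi^*_\mu(w_\nu)),\qquad c\neq0,
$$
where $\psi_1,\psi_2$ and $\psi_1^*,\psi_2^*$ are bases of the two null spaces. The flip corresponds to $\xi_1\xi_2=-1$. It produces a translate of the lattice, so the determinant is still zero. Hence some null vector vanishes at both black corners, or some transposed null vector vanishes at both white corners. These corners are two of the three neighbours of a middle vertex, and Lemma~\ref{lem:zeros} is contradicted.

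If $\gcd(i,j,k,\ell)=1$, then $q=i$. In lattice units, $N$ has area $m/2$, and its sides have lengths $\gcd(i,k)$, $\gcd(i,\ell)$, $\gcd(j,k)$ and $\gcd(j,\ell)$. Pick's formula gives~\eqref{genus}.
\end{proof}

\noindent{\bf Example.} For Somos-4 we have $(i,j,k,\ell)=(3,1,2,2)$ and $\om=(1/3,2/3)$. The vertices of $N$ are $(0,\pm1/2)$, $(-1/2,0)$ and $(1/6,0)$, and the only gaseous slope is $(-1/6,0)$. For $(6,2,5,3)$ there are two gaseous slopes.

\section{Holes that survive a change of parameters}\label{sec:persist}

Fix a rational $\om_0$ of denominator $q$, a hole $O$ of slope $s_0$, and an open arc $J$ of $\partial O$. We study the rational parameters
$$
\om'=\om_0+\left(\frac1L,\frac1{ML}\right),
$$
where $M$ is a large integer and $L\ge M$ is a multiple of $q$. The constants in this section do not depend on $M$ or $L$. The period group $\Lambda'$ of $\om'$ has index at least $ML/q$. It contains the shifts $v_1=(q,-qM)$ and $v_2=(L,0)$, which are also periods of $\om_0$. In particular, it has a fundamental domain of diameter $O(L)$.

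\subsection{How a hole splits}
\begin{Lemma}\label{lem:close}
We have $|R_{\om'}-R_{\om_0}|\le C/L$, locally uniformly on $O$.
\end{Lemma}
\begin{proof}
The lattice of $\om'$ agrees with a translate of the lattice of $\om_0$ on each strip where $\lfloor q(\theta+u/L+r/ML)\rfloor$ is constant. Cut these strips into parallelograms $D$ with sides of order $L$. It suffices to estimate each $D$ with an error $O(L)$, working in the lattice of $\om_0$.

For the upper bound, fix the edges leaving $D$; there are $e^{O(L)}$ choices. The remaining weighted sum is the modulus of a minor of $K_B$. Its square is at most the determinant of $\Pi K_B^*K_B\Pi$ on the range of $\Pi$, where $\Pi$ projects on the columns of the minor. The operator $K_B^*K_B$ has finite range, and its spectrum lies in a fixed compact subset of $(0,\infty)$. Expanding the logarithm in a power series, we get
$$
\log\det(\Pi K_B^*K_B\Pi)=\tr\left(\Pi\log K_B^*K_B\right)+O(L)=2|D|R_{\om_0}(B)+O(L).
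$$

For the lower bound, let $D'$ be $D$ with a margin of large constant width removed. By the Gibbs property and the subadditivity of entropy, the mean of $\log Z(D',h)$ under $\mu_{s_0}$ is at least $-|D|\sigma_{\om_0}(s_0)-O(L)$. The mean height is $O(1)$-flat. Lemma~\ref{lem:average}, applied to many independent samples, gives one $O(1)$-flat pattern with the same lower bound. Take an $O(1)$-flat matching of slope $s_0$ in the lattice of $\om'$, and apply Lemma~\ref{lem:glue} in each $D$. We obtain $\sigma_{\om'}(s_0)\le\sigma_{\om_0}(s_0)+C/L$, which is the required bound.
\end{proof}

\begin{Lemma}\label{lem:strips}
There are an open disc $W$ centred on $J$, and a sequence of values of $M$ tending to infinity, with the following property. If $E\subset O\cap W$ is compact, then for every large $M$ in the sequence, $E$ lies in a hole of $\om'$ for arbitrarily large $L$.
\end{Lemma}
\begin{proof}
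Since $R_{\om_0}$ is affine on $O$, the function $\Phi_L=L(R_{\om'}-R_{\om_0})$ is convex there. By Lemma~\ref{lem:close} it is locally bounded, hence locally Lipschitz, uniformly in $M$ and $L$. On a compact subset of $O$, the slope $s=\nabla R_{\om'}$ is therefore within $C/L$ of $s_0$. By (K2), the amoeba of $\om'$ has area $O(L^{-2})$ in this subset.

On the rest, $s$ is a lattice slope, so $(s-s_0)\cdot v_1$ and $(s-s_0)\cdot v_2$ are integers, the $v_\nu$ being viewed as translations. Fix $M$ and let $L\to\infty$. The first integer is then $0$. Thus $\nabla\Phi_L$ is an integer multiple of a fixed vector, which is orthogonal to $v_1$ and has length of order $1$.

Along a subsequence, $\Phi_L$ converges to a convex function that is affine on each of a locally finite family of bands of $O$, parallel to $v_1$. On a compact subset of an open band the gradients converge uniformly, so a single hole of $\om'$ covers all but $o(1)$ of its area. As holes are convex, each such compact set eventually lies in this hole.

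As $M\to\infty$, the direction of $v_1$ tends to that of $(1,1)$. Choose a small closed disc in $O$ such that every line of this direction through it crosses $J$ transversally. The number of bands that meet the disc is bounded independently of $M$. Along a subsequence, one of them therefore converges to a band that covers an open part of the disc. The two lines bounding this band enclose an arc of $J$. Take $W$ centred on this arc, with its closure strictly between the lines.
\end{proof}

\subsection{A bound for two unmatched vertices}
Consider a large torus covered by the lattice of $\om'$, with field $B$. Let $Z$ be its partition function, and $Z(b,w)$ the partition function when a black vertex $b$ and a white vertex $w$ are deleted. Put $Y(b,w)=Z(b,w)/Z$.

\begin{Lemma}\label{lem:monomer}
Let $B\in O$ and let $L$ be large. On all sufficiently large tori, $Y(b,w)\le e^{CL}$ for all $b$ and $w$.
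\end{Lemma}
\begin{proof}
Superimpose a matching that misses $b,w$ and one that misses $b',w'$. The path from $b$ ends at $w$ or at $b'$. Exchanging the matchings along it gives
$$
Z(b,w)Z(b',w')\le Z\cdot Z(b,w,b',w')+Z(b,w')Z(b',w).
$$
If $b'$ is adjacent to $w$, we may add the edge $b'w$ in both terms on the right. Hence
\begin{equation}\label{super}
Y(b,w)Y(b',w')\le C\,Y(b,w'),
\end{equation}
and this is also clear if $b=b'$ or $w=w'$. Suppose that $w$ is adjacent to $b+v$, with $v\in\Lambda'$. Iterating gives $Y(b,w)^p\le C^{p-1}Y(b,w+(p-1)v)$ for all $p$. The torus is finite, so $Y(b,w)\le C$.

For general $w$, choose $b'$ adjacent to $w$, and $w'$ adjacent to a translate of $b$, with $|b'-w'|=O(L)$. By~\eqref{super}, it remains to prove that $Y(b',w')\ge e^{-CL}$.

The slope $s$ of the limiting measure is close to $s_0$. The mean height is affine plus $\Lambda'$-periodic, hence $O(L)$-flat. Height differences at distance $\rho$ have Gaussian tails on the scale $\sqrt\rho$, by the martingale argument of~\cite{CEP}. Let $\rho$ be a large constant times $L$. With probability at least $1/2$, the matching $h$ is then $O(L)$-flat within distance $\rho$ of $b'$, with a constant that does not depend on $\rho/L$.

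Orient the edges of such a matching from black to white, and all other edges from white to black. Compare $h$ with a height function approximating $s\cdot x+\eps|x-b'|$, for a small fixed $\eps$. Their difference has at least $c\rho$ disjoint level cycles that surround $b'$ and $w'$ within distance $\rho$. These cycles are directed, and one of them has length $O(\rho)$.

Next, choose a brickwork that does not contain the matching edge at $b'$. Follow alternately the matching and the brickwork, starting from $b'$. Every two steps advance horizontally in a fixed direction, so this directed path meets the cycle within $O(\rho)$ steps. The same works backwards from $w'$. We obtain a simple directed path of length $O(L)$ from $b'$ to $w'$. Switching the edges along it uncovers $b'$ and $w'$. This map is at most $e^{CL}$-to-one and changes the weight by a factor at most $e^{CL}$.
\end{proof}

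\subsection{Open sets of parameters}
\begin{propo}[{\bf Persistence}]\label{prop:persist}
There are an open disc $W$ centred on $J$, and non-empty open sets $U_n\subset\T$ converging to $\{\om_0\}$, with the following property. For any rational $\om_n\in U_n$, there are holes $O_n$ of $\om_n$ that eventually contain each compact subset of $O\cap W$, and all of whose limit points lie in $\overline O$.
\end{propo}
\begin{proof}
Take $W$ from Lemma~\ref{lem:strips}. Let $E\subset O\cap W$ be compact and convex, with non-empty interior. We may assume that the closed $\eta$-neighbourhood of $E$ lies in $O$ and in a hole of $\om'$, where $\eta>0$ only depends on $E$. We shall prove that, for $M$ and then $L$ large, $E$ avoids the amoeba of every rational $\om$ close enough to $\om'$. This is sufficient. Indeed, we can let $E$ exhaust $O\cap W$. By the continuity of $R$, the components containing these sets have slopes tending to $s_0$. So they are holes, and their limit points lie in $\partial\sigma_{\om_0}(s_0)=\overline O$.

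\smallskip
We first bound an inverse Kasteleyn operator. Let $\tilde K_B$ be obtained from the operator $K_B$ of $\om'$ by flipping $p$ disjoint ladders, with $B$ within $\eta$ of $E$. On a torus, the partition function is half a signed sum of four Kasteleyn determinants, and it dominates each of them. By Lemma~\ref{lem:flip}, the largest of the four determinants for $\tilde K_B$ is at least $2^{-p-1}$ times the corresponding one for $K_B$. Since $K_B$ is invertible, its four torus inverses converge to $K_B^{-1}$ as the torus grows. The four ratios of determinants therefore converge to the finite-rank determinant $\det(K_B^{-1}\tilde K_B)$, which cannot vanish. So $\tilde K_B$ is invertible, and its torus inverses converge as well.

A cofactor is at most the corresponding partition function with two vertices deleted. Lemmas~\ref{lem:flip} and~\ref{lem:monomer} thus give $|\tilde K_B^{-1}(b,w)|\le2\cdot4^pe^{CL}$, unless $b$ or $w$ is a middle vertex of a flipped ladder. Within a hole, changing $B$ to $B'$ multiplies $K_B^{-1}(b,w)$ by $\exp((B'-B)\cdot(b-w)^\perp)$, as one sees by shifting contours in its Fourier integral. The same is then true for the finite perturbation $\tilde K_B$. Choosing the best $B'$, we find for $B\in E$
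\begin{equation}\label{decay}
|\tilde K_B^{-1}(b,w)|\le4^p\,e^{C_0L-\eta|b-w|}.
\end{equation}

Put $\rho=2C_0L/\eta$. Let $\om$ be so close to $\om'$ that the difference of their phases varies by less than the reciprocal of the denominator of $\om'$ on any square of radius $3\rho$. On such a square, the lattice of $\om$ is obtained from a translate of that of $\om'$ by flipping some ladders of a single $\Lambda'$-orbit. Their number is
$$
p\le C(\rho+L)^2/(ML)\le C_1L/M,
$$
where $C_1$ depends on $E$.

Suppose that $B\in E$ lies in the amoeba of $\om$. Take a null vector $\psi$ with $\sup|\psi|=1$, and a vertex $b$ with $|\psi(b)|\ge1/2$. Use the square centred at $b$. If $b$ is a middle vertex of a flipped ladder, the equation at the other middle vertex lets us replace it by a corner with $|\psi(b)|\ge c>0$. For $M$ large, some concentric square $Q$ of radius between $\rho$ and $2\rho$ has no flipped ladder near its boundary. Now $\tilde K_B(\psi1_Q)$ is bounded and supported along $\partial Q$. Applying $\tilde K_B^{-1}$ and~\eqref{decay}, we get
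$$
c\le|\psi(b)|\le C\rho\,4^{C_1L/M}e^{-C_0L}.
$$
This is false for $M$ and $L$ large.
\end{proof}

\section{The facets}\label{sec:facets}

\subsection{The limit shape for rational parameters}\label{sec:formula}
Let $\om$ be rational. We use the notation of (K3). By Theorem~\ref{thm:open}, $\Sigma$ has $g$ ovals.

Define a bounded harmonic function $c$ on $\Sigma$ as follows. On an arc of the outer circle where $s\cdot\tau=1/2$, it equals $-|y_2|/2-s\cdot y$, where $y$ is any point of the side of $\Omega$ parallel to $\tau$. This does not depend on $y$, nor on $\tau$ when $s$ is a vertex of $N$. On each oval, $c$ is constant and has zero flux. These conditions determine $c$, and $\pi c$ has a single-valued harmonic conjugate $c^*$. For $x\in\rs^2$, put
$$
F_x=x\cdot\zeta+\pi c+\ii c^* .
$$
The real part of $F_x$ is locally constant on the boundary. By reflection, $dF_x$ is meromorphic on the compact curve, with at most simple poles at the punctures. If it has $p$ poles, then it has $2g-2+p$ zeros.

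At a puncture on the side with normal $\tau$, the function $\im F_x$ tends to $\pm\infty$ according to the sign of $(x-y)\cdot\tau^\perp$, with $y$ as above. Let $\nu$ be the number of changes of this sign around the outer circle. The vectors $\tau$ point alternately clockwise and counterclockwise along $\partial\Omega$. So $\nu=4$ if $x\in\Omega$, and $\nu\le2$ otherwise. Now $\im F_x$ has two critical points on each oval, and one on each arc between poles of the same sign. This accounts for $2g+p-\nu$ zeros. Hence:
\begin{itemize}
\item for $x\notin\Omega$ there is no other zero;
\item for $x\in\Omega$ there are two \emph{extra zeros}, which are either conjugate or lie on the same oval or arc.
\end{itemize}
The same count shows that for $x\ne0$ the zeros of $x\cdot d\zeta$ are simple and lie on the boundary. Consequently, for $P\in\Sigma$ there is a unique $x(P)$ such that $dF_x(P)=0$, and it lies in $\Omega$. These points form the \emph{liquid region}. For a boundary point $P$ other than a puncture, there is a unique $x(P)$ for which $P$ is a multiple zero. These points trace the \emph{arctic curves}.

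\begin{Theorem}[{\bf Integer parameters}]\label{thm:rational}
For rational $\om$, the limit shape is $C^1$ in $\Omega$ and satisfies
$$
\nabla H(x)=s,\qquad H(x)=s\cdot x+c,
$$
where $s$ and $c$ are evaluated at an extra zero of $dF_x$ in $\overline\Sigma$. It has exactly $g$ gaseous facets.
\end{Theorem}
\begin{proof}
Take the second formula as a definition. The values $s$ and $c$ are constant on each oval and arc, and the zeros move continuously, so both are continuous in $x$. Off the arctic curves we can differentiate the critical value, which gives $\nabla H=s$. Hence $H$ is $C^1$.

Let $y$ be interior to a side of $\Omega$. Then $dF_y$ has no pole on the corresponding part of the outer circle, and no extra zero. As $x\to y$, the extra zeros must approach the arc between poles of $dF_y$ that contains this part. There $s\cdot y+c=-|y_2|/2$. So $H$ is admissible.

Define $H^*(x)=\im F_x(P)$, where the zero $P$ is chosen as follows. In the liquid region it is the zero in $\Sigma$. If the extra zeros lie on an arc with three zeros, it is the middle one. If they lie on an oval, or on an arc with two zeros, it is the lowest local maximum of $\im F_x$. Whenever two zeros merge, $P$ is one of them. Thus $H^*$ is continuous and piecewise analytic, with $\nabla H^*=B(P)^\perp$. The field $B(P)$ is therefore divergence-free, and it belongs to $\partial\sigma(\nabla H)$. For every compactly supported Lipschitz function $\varphi$,
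$$
\int\sigma(\nabla H+\nabla\varphi)-\int\sigma(\nabla H)\ge\int B\cdot\nabla\varphi=0 .
$$
Given an admissible $v$, take $\varphi=(v-H-\eps)_+-(H-v-\eps)_+$ and let $\eps\to0$. This shows that $H$ is the minimizer.

It remains to find a facet for each oval. For all but finitely many points $P$ of the oval, the zero of $dF_{x(P)}$ at $P$ is exactly double. Otherwise differentiation would show that $x(P)$ is constant, and $dF_x$ would vanish identically. Call such a point \emph{ordinary}. A small change of $x$ splits the double zero into a local maximum and a local minimum. Hence:
\begin{itemize}
\item[$(*)$] Arbitrarily near an ordinary point $P$ there are four points of the oval, and arbitrarily near $x(P)$ there is a closed disc $V'$, such that for $x\in V'$ the values of $\im F_x$ at these points go strictly up, down, up, down in cyclic order.
\end{itemize}
This alternation forces four zeros on the oval. So $V'$ lies in the corresponding facet.
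\end{proof}

\subsection{Stability}
We regard $c$ as a function of $s$, and $c^*$ as a function of $B$ on the amoeba. The latter is defined up to an additive constant.

\begin{Lemma}\label{lem:stable}
Let $\om$ tend to $\om_0$, all these parameters being rational.
\begin{itemize}
\item[(a)] The additive constants can be chosen so that $c^*_\om(B_\om)\to c^*_{\om_0}(B)$ whenever $B_\om\to B$, the points lie in the respective amoebas, and $\nabla R_{\om_0}(B)$ is an interior slope.
\item[(b)] $\nabla H_\om\to\nabla H_{\om_0}$, locally uniformly on the liquid region of $\om_0$.
\end{itemize}
\end{Lemma}
\begin{proof}
On $\Sigma$ we have $dc=-x(P)\cdot ds$ and $dc^*=-x(P)\cdot dB^\perp$, with $x(P)$ bounded. Given three points of an oval, there is an $x$ such that $\im F_x$ takes the same value at all three. This forces extra zeros, so $x\in\Omega$. Hence $c^*$ is also Lipschitz across each hole, with a uniform constant, and we extend it to the holes with this constant.

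By Theorem~\ref{thm:law}, the functions $H_\om$ and their energies converge. By lower semicontinuity, the energies also converge on each disc. Since $\sigma_{\om_0}$ is strictly convex at interior slopes, $\nabla H_\om\to\nabla H_{\om_0}$ in measure on the liquid region. The functions $c_\om$ are uniformly Lipschitz and satisfy $c_\om(\nabla H_\om)=H_\om-x\cdot\nabla H_\om$. So $c_\om\to c_{\om_0}$, locally uniformly on interior slopes.

(a) Use $s+B$ as a coordinate on the graph of $\partial\sigma_\om$. In this coordinate $s$ and $B$ are $1$-Lipschitz, and they converge locally uniformly as $\om\to\om_0$. Holomorphy gives
$$
dc^*\wedge ds_\mu+dc\wedge dB^\perp_\mu=0,\qquad \mu=1,2 .
$$
These identities also hold on the holes, where $ds=dc=0$. Jacobians are weakly continuous under uniform limits of uniformly Lipschitz maps. Hence any subsequential limit of $c^*_\om$ satisfies the identities for $\om_0$. They determine $dc^*$ on the connected surface $\Sigma$ of $\om_0$, where $ds_1\wedge ds_2\ne0$. This proves (a).

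(b) Suppose that the convergence fails along points tending to a liquid point $x_0=x(P_0)$. Choose $\eps$ so small that the function $F_{x_0}$ of $\om_0$ omits the value $F_{x_0}(P_0)$ on the circle $|s-s(P_0)|=\eps$. By convergence in measure, there are points $x'\to x_0$ with $\nabla H_\om(x')\to s(P_0)$. Walk straight from $x'$ towards the bad point, and stop at the first $x''$ where $|\nabla H_\om-s(P_0)|=\eps$. Along this segment $s$ and $B$ are bounded, so $\pi H_\om+\ii H^*_\om$ changes by $o(1)$. This quantity is the critical value of $F_x$. By (a) and the convergence of $c_\om$, we obtain in the limit a point of the circle where $F_{x_0}$ equals $F_{x_0}(P_0)$, a contradiction.
\end{proof}

\subsection{Generic parameters}
\begin{propo}\label{prop:facet}
Let $\om_0$ be rational, let $P$ lie on the oval of slope $s_0$, and let $V$ be a neighbourhood of $x(P)$. Arbitrarily near $\om_0$ there is a non-empty open set of parameters $\om$ for which $V$ meets a gaseous facet of $H_\om$, with slope arbitrarily near $s_0$.
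\end{propo}
\begin{proof}
Let $J$ be an arc of ordinary points $P'$ with $x(P')\in V$. Apply Proposition~\ref{prop:persist} to $J$. Then apply $(*)$ at the centre of $W$, with the four points in $W$ and with $V'\subset V$.

For rational $\om_n\in U_n$, the four points are limits of points of the convex curves $\partial O_n$, in the same cyclic order. By Lemma~\ref{lem:stable}(a), the strict alternation holds at these points for $n$ large and all $x\in V'$. By Theorem~\ref{thm:rational}, $H_{\om_n}$ is then affine on $V'$, with the slope of $O_n$.

The choice of $\om_n$ was arbitrary. Fix a closed disc $E\subset O\cap W$ and a large $n$. For every rational $\om\in U_n$, the function $R_\om$ is affine on $E$, the function $H_\om$ is affine on $V'$, and the two gradients agree. By Proposition~\ref{prop:entropy} and Theorem~\ref{thm:law}, this remains true for every $\om\in U_n$.
\end{proof}

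We can now prove the main result.

\begin{Theorem}[{\bf Dense facets}]\label{thm:main}
For all $\om$ in a dense $G_\delta$ subset of $\T$:
\begin{itemize}
\item[(a)] the slopes of the gaseous facets of $H_\om$ are dense in $N_\om$;
\item[(b)] every open disc of $\Omega_\om$ on which $H_\om$ is not affine meets a gaseous facet.
\end{itemize}
In particular, there are infinitely many gaseous facets, and the union of all facets is open and dense in $\Omega_\om$.
\end{Theorem}
\begin{proof}
Every non-empty open subset of $\T$ contains rational parameters whose shortest period is arbitrarily long, since a bounded period confines $\om$ to finitely many lines. For such parameters the lattice slopes are arbitrarily dense. By Theorem~\ref{thm:open}, each interior one belongs to an oval.

(a) Fix a disc $S$ with rational centre and radius. Among the parameters for which $S$ meets the interior of $N_\om$, the rational ones that have an oval with slope in $S$ are dense. By Proposition~\ref{prop:facet}, the parameters that have a gaseous facet with slope in $S$ contain a dense open subset of them. Apply Baire's theorem to the countably many discs $S$.

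(b) Fix an open disc $V$ with rational centre and radius. Let $U$ be the set of parameters such that $\overline V\subset\Omega_\om$ and $H_\om$ is not affine on $V$. It is open, by Theorem~\ref{thm:law}. By Baire's theorem, it suffices to show that $V$ meets a gaseous facet on a dense open subset of $U$.

Let $\om_0\in U$ be rational. The gradient of $H_{\om_0}$ is continuous, and takes finitely many values outside the liquid region. So $V$ meets the liquid region, where this gradient is injective. By Lemma~\ref{lem:stable}(b) and the stability of the topological degree, $\nabla H_{\om_1}(V)$ contains a fixed disc for all rational $\om_1$ near $\om_0$. Choose $\om_1$ with a lattice slope in this disc.

For this parameter, the extra zeros lie on the corresponding oval for some points of $V$, but not for all. Since $V$ is connected, some $x\in V$ gives a multiple zero $P$ on the oval. That is, $x(P)\in V$. Proposition~\ref{prop:facet} now provides the required open set, arbitrarily near $\om_1$.
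\end{proof}

\section{Perspectives}

\subsection{Other irrational parameters}
Theorem~\ref{thm:main} is a statement about Baire category. Its proof relies on very good rational approximations. It says nothing about Lebesgue-almost every parameter, nor about any given algebraic one. We expect the conclusion to hold whenever $1,\alpha,\beta$ are linearly independent over the rationals, but we have not proved it. The one-dimensional analogue, Cantor spectrum for Sturmian Schr\"odinger operators, is known for every irrational frequency~\cite{BIST}.

\subsection{The set between the facets}
For a generic parameter, the liquid region is replaced by a closed nowhere dense set. We do not know its area or its Hausdorff dimension. We also do not know exactly which slopes are gaseous. Lemma~\ref{lem:strips} shows that a hole splits into a controlled number of bands, but it does not identify the band that survives. Doing so might extend Theorem~\ref{thm:open} to irrational parameters.

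\end{document}
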